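# Dynamical tunneling of every mode in quantum mushroom billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a rigorous, mode-by-mode account of dynamical tunneling in Bunimovich's mushroom billiard. In every mushroom, the tunneling model of Barnett and Betcke bounds the weight of each mode in the foot from below, up to a factor subexponential in the wavenumber $k$. For all foot depths outside a set of Hausdorff dimension zero the bound is sharp. Regular modes then correspond one-to-one to half-disc modes, and their foot weights and level shifts equal the model's rate up to a factor $\exp O(k^{8/9}\log k)$. For these depths Percival's dichotomy holds with no exceptional subsequence: every semiclassical measure lives on a single invariant torus or in the closure of the chaotic region. We also prove the $E^{-1/3}$ density law in the range of weights that this precision resolves.

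**In a billiard with mixed dynamics, rays cannot pass between the regular and chaotic regions, but waves can. Barnett and Betcke [1] measured this leakage in the mushroom, modeled it by the tail of a Bessel function, and tested Percival's conjecture that modes nevertheless separate into two families. Gomes [5] later proved the conjecture for almost every foot depth, after discarding a set of modes of density zero. We treat three questions left open by this work. i) Is the Bessel tail the true size of the leakage? ii) Can the discarded modes be regular–chaotic superpositions? iii) How many modes leak by a given amount? The key is an inequality, valid in every mushroom, showing that tunneling cannot be canceled by interference.**

## I. Introduction

Fix $0<r<R$ and $a>0$. The mushroom $\Omega=\Omega_a$ of Bunimovich [2] is the union of a hat, an opening and a foot:
$$D=\{x^2+y^2<R^2,\ y>0\},\qquad I=(-r,r)\times\{0\},\qquad F=(-r,r)\times(-a,0).$$
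The shape in [1] has $R=3/2$, $r=1/2$, $a=1$. A unit-speed ray in the hat conserves the modulus of its angular momentum $L$. Rays with $|L|=\tau>r$ never reach $I$, and fill an invariant torus with caustic radius $\tau$. These tori form the regular region. The flow is ergodic on the complementary chaotic region [2].

A *mode* is a real, $L^2$-normalized Dirichlet eigenfunction, $-\Delta\phi=E\phi$ with $E=k^2$. We measure its leakage by the foot weight and the base weight,
$$w=\int_F\phi^2,\qquad \beta=\frac1E\int_{-r}^r|\partial_y\phi(x,-a)|^2\,dx .$$
In polar coordinates the normalized Dirichlet modes of $D$ are
$$\psi_\sigma=N_\sigma J_m(k_\sigma\rho)\sin m\theta,\qquad \sigma=(m,n),\quad m,n\ge1,$$
where $k_\sigma R$ is the $n$th positive zero of $J_m$. We call $\sigma$ a *label*, put $\lambda_\sigma=k_\sigma^2$ and $\tau_\sigma=m/k_\sigma$, and extend $\psi_\sigma$ by zero to $\Omega$. The model of [1] takes the tunneling strength to be
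$$\gamma_\sigma=\int_{D\cap\{\rho<r\}}\psi_\sigma^2 .$$

Percival [3] conjectured that modes split into regular and chaotic families, in proportion to phase-space volume. Galkowski [4] proved that along a subsequence of density one, every semiclassical measure is a multiple of Liouville measure on the chaotic region. Gomes [5], adapting Hassell's variation of a parameter [6], proved the conjecture for almost every $a\in(0,2]$. His theorem concerns a density-one set of modes. It does not place a regular mode on one torus or determine its leakage.

Bäcker *et al.* [7] refined the tunneling model by a random-wave argument and found close agreement with experiment and numerics. Orel and Robnik [8] studied the fraction of mixed states numerically. Sharp exponential decay of whispering-gallery modes is known in the disc [9], where variables separate. To our knowledge no sharp tunneling bound has been proved for the mushroom.

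After collecting tools in Sec. II, we show in Sec. III that every mode of every mushroom satisfies
$$w\ \ge\ e^{-o(k)}\sum_\sigma\gamma_\sigma\langle\phi,\psi_\sigma\rangle^2 .$$
In Sec. IV we exclude resonances for all $a$ outside a set of Hausdorff dimension zero. In Sec. V these facts combine into
$$\langle\phi,\psi_\sigma\rangle^2\ \le\ e^{o(k)}\min\Big(\frac{w}{\gamma_\sigma},\frac{\gamma_\sigma}{w}\Big)\qquad(k/2\le k_\sigma\le2k).$$
So a mode can only contain half-disc modes whose predicted leakage matches its own. This gives the tunneling law and the classification of semiclassical measures. Sec. VI counts modes by leakage, and Sec. VII lists what remains open.

## II. Analytic methods

Throughout, $k$ is large. Constants $C,c$ depend only on $r$, $R$ and a compact interval of depths containing $a$. We write
$$\Lambda=k^{2/3}\log k,\qquad K=k^{8/9}(\log k)^{1/3},\qquad \Xi=k^{8/9}\log k,\qquad \ell=\Lambda/k,$$
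so that $\log k\ll\Lambda\ll K\ll\Xi\ll k$.

### A. Half-disc modes and local estimates

Define the tunneling action by $S(\tau)=0$ for $\tau\le r$, and
$$S(\tau)=\tau\operatorname{arccosh}(\tau/r)-\sqrt{\tau^2-r^2}\qquad(\tau\ge r).$$
It is strictly increasing for $\tau\ge r$. The following facts are checked in App. A.

**Lemma 1.** *For large $k_\sigma$ and $k$:*

*(a) $N_\sigma\le k_\sigma^C$ and $\log\gamma_\sigma=-2k_\sigma S(\tau_\sigma)+O(\log k_\sigma)$.*

*(b) $\|\partial_y\psi_\sigma\|_{L^2(I)}^2\le k_\sigma^C\gamma_\sigma$, the derivative being taken from the hat.*

*(c) The cluster $\mathcal M=\{\sigma:|k_\sigma-k|\le1/k\}$ has $O(k^{2/3})$ elements, with distinct values of $m$.*

Lommel's integral [10] gives, for $\nu>0$,
$$\int_0^sJ_\nu(k\rho)^2\rho\,d\rho=\frac{s^2}2\Big[J_\nu'(ks)^2+\Big(1-\frac{\nu^2}{k^2s^2}\Big)J_\nu(ks)^2\Big]\le\frac{s^2}2\big[J_\nu'(ks)^2+J_\nu(ks)^2\big].\tag{1}$$

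We use the usual interior derivative estimates, also at straight walls, where $\phi$ extends by odd reflection. Extended by zero, $|\phi|$ satisfies $\Delta|\phi|\ge-k^2|\phi|$. Hence, up to the boundary,
$$|\phi(p)|\le Ck\,\|\phi\|_{L^2(\Omega\cap B(p,1/k))}.\tag{2}$$
Finally, if $(\Delta+k^2)u=0$ in $B(p,4h)$, then $e^{kz}u$ is harmonic in three dimensions. The three-ball inequality [11] gives, for an absolute $\vartheta\in(0,1)$,
$$\sup_{B(p,2h)}|u|\le Ce^{4kh}\Big(\sup_{B(p,h)}|u|\Big)^{\vartheta}\Big(\sup_{B(p,4h)}|u|\Big)^{1-\vartheta}.\tag{3}$$
Below, $\vartheta$ denotes various fixed exponents in $(0,1)$.

### B. Sparse sums of Bessel functions

Half-disc modes of nearly equal energy could interfere destructively on the opening. The next lemma limits this effect. It is a Bessel analog of Turán's lemma for exponential sums [12].

**Lemma 2.** *Let $B(x)=\sum d_mJ_m(kx)$, summed over $O(k^{2/3})$ distinct integers $m\in[1,2kR]$. Then*
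$$B_*:=\max_m|d_m|\big(|J_m(kr)|+|J_m'(kr)|\big)\le e^{C\Lambda}\|B\|_{L^2(r-2\ell,r)}.$$

*Proof.* In the complex disc $|z-r|\le10\ell$, Bessel's equation is a first-order system for $(J_m(kz),J_m'(kz))$ with coefficients $O(k)$. By Gronwall's inequality,
$$|J_m(kz)|+|J_m'(kz)|=e^{O(\Lambda)}\big(|J_m(kr)|+|J_m'(kr)|\big)\tag{4}$$
there. In particular $|B|\le e^{C\Lambda}B_*$ in this disc.

Put $\eta=\|B\|_{L^2(r-2\ell,r)}$ and $z_0=r-\ell$. We may assume $\eta\le B_*$. The primitive $\int_{z_0}^zB$ is bounded by $\eta$ on $[r-2\ell,r]$. The two-constants theorem in the disc $|z-z_0|<4\ell$, followed by Cauchy's estimate, gives
$$|B(z)|\le e^{C\Lambda}\eta^\vartheta B_*^{1-\vartheta}\qquad(|z-z_0|\le2\ell).$$

The operator $\mathcal L=(z\partial_z)^2+k^2z^2$ multiplies $J_m(kz)$ by $m^2$. Fix $m$, and apply $\mathcal L-m'^2$ to $B$ for each other index $m'$ in turn. At each step shrink the radius by $1/k$, so that the bound grows by a factor of at most $k^C$. The total factor is $e^{C\Lambda}$, and the final radius exceeds $\ell$. Since $|m^2-m'^2|\ge1$,
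$$|d_mJ_m(kz)|\le e^{C\Lambda}\eta^\vartheta B_*^{1-\vartheta}\qquad(|z-z_0|\le\ell).$$
Cauchy's estimate and (4) now give $B_*\le e^{C\Lambda}\eta^\vartheta B_*^{1-\vartheta}$, which proves the lemma. ∎

## III. Lower bounds in every mushroom

**Theorem 1.** *For every $a>0$, every mode with $k$ large satisfies*
$$\sup_{\Omega\cap(F\cup\{\rho\le r\})}\phi^2+\sum_\sigma\gamma_\sigma\langle\phi,\psi_\sigma\rangle^2+\sum_{\sigma\notin\mathcal M}\langle\phi,\psi_\sigma\rangle^2\le e^{C\Lambda}w,\tag{5}$$
$$w\le e^{CK}\beta.\tag{6}$$

Since $1=w+\sum_\sigma\langle\phi,\psi_\sigma\rangle^2$, Lemma 1(a) and (5) imply
$$w\ge e^{-2kS(R)-C\Lambda}.\tag{7}$$

The proof uses the two suprema
$$M=\sup\{|\phi|:\ y<0\ \text{ or }\ \rho<r+6\ell\},\qquad M_0=\sup\{|\phi|:\ y\le-\ell\}.$$

### A. From the foot to the hat

We first show that smallness in the foot spreads to a neighborhood of the opening. Let $d$ be the distance to $I$. Let $Z$ be the part of $\overline\Omega\cap\{d\le5\ell\}$ at distance at least $\ell/2$ from the reentrant corners $(\pm r,0)$.

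Each point of $Z$ is joined within $Z$ to the line $y=-2\ell$ by a path of length $O(\ell)$. Take $h=\ell/100$. A ball of radius $4h$ centered in $Z$ meets at most one straight wall, across which we reflect. A bounded number of applications of (3) gives
$$\sup_Z|\phi|\le e^{C\Lambda}M_0^\vartheta M^{1-\vartheta}.$$

In polar coordinates $(\rho',\theta')$ at a reentrant corner, $\phi$ is a series in $J_{2s/3}(k\rho')\sin(2s\theta'/3)$, $s\ge1$. By orthogonality and (1), its $L^2$ norm on the sector $\rho'<\ell$ is controlled by $\phi$ and $\nabla\phi$ on the arc $\rho'=\ell$. These are controlled by $\sup_Z|\phi|$. Caccioppoli's inequality then gives
$$\|\phi\|_{H^1(\Omega\cap\{d<3\ell\})}\le\varepsilon:=e^{C\Lambda}M_0^\vartheta M^{1-\vartheta}.\tag{8}$$

Next we turn $\phi$ into an approximate mode of the half-disc. Choose a cutoff $\chi$ that vanishes for $d\le\ell$, equals 1 for $d\ge2\ell$, and has first and second derivatives $O(k)$. Then $\chi\phi\in H_0^1(D)$, and $\|(\Delta+k^2)\chi\phi\|_{L^2(D)}\le k^C\varepsilon$. Expanding $\chi\phi=\sum c_\sigma\psi_\sigma$ on $D$, we obtain
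$$\sum_\sigma(\lambda_\sigma-k^2)^2c_\sigma^2\le k^C\varepsilon^2.\tag{9}$$

Split the expansion as $u+v$, where $u$ contains the labels in $\mathcal M$. Outside $\mathcal M$ we have $|\lambda_\sigma-k^2|\ge1$, so $\|v\|+\|\Delta v\|\le k^C\varepsilon$. Because $D$ is convex, $\|v\|_{H^2(D)}\le k^C\varepsilon$ [13]. Because $u+v$ vanishes near $I$, the trace theorem gives
$$\|\partial_yu\|_{L^2(I)}\le k^C\varepsilon .$$

By (9), $|c_\sigma||k_\sigma-k|\le k^C\varepsilon$. So replacing $k_\sigma$ by $k$ in the Bessel factors changes each term of $u$, and its $\theta$-derivative, by at most $k^C\varepsilon$. On the positive $x$-axis $\partial_\theta=x\partial_y$. Therefore
$$B(x)=\sum_{\sigma\in\mathcal M}m\,c_\sigma N_\sigma J_m(kx)\quad\text{satisfies}\quad\|B\|_{L^2(0,r)}\le k^C\varepsilon .$$
Apply Lemma 2. Then use (1) for $\rho<r$ and (4) for $r\le\rho\le r+7\ell$, and restore $k_\sigma$. The result is
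$$\|c_\sigma\psi_\sigma\|_{L^2(\{\rho<r+7\ell\})}\le e^{C\Lambda}\varepsilon\qquad(\sigma\in\mathcal M).\tag{10}$$

Combining (2), (8), (10) and the bound on $v$, we get
$$M\le e^{C\Lambda}(\varepsilon+M_0)\le e^{C\Lambda}M_0^\vartheta M^{1-\vartheta}.$$
Hence, for a fixed constant $C_0$,
$$M\le e^{C_0\Lambda}M_0.\tag{11}$$
By (2), $M_0\le Ck\sqrt w$, so both $M$ and $\varepsilon$ are at most $e^{C\Lambda}\sqrt w$. By (8), the sequences $\langle\phi,\psi_\sigma\rangle$ and $c_\sigma$ differ by at most $\varepsilon$ in $\ell^2$. Now (9), (10) and $\gamma_\sigma\le1$ give (5). ∎

### B. From the base to the foot

The difficulty in (6) is that evanescent waves in the foot may never reach the base. We show that their amplitudes are values of one bounded analytic function, so that the slowly decaying waves control the rest. Analyticity in the evanescent frequency was used for a qualitative uniqueness theorem by Bonnet-Ben Dhia *et al.* [14].

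Both $w$ and $\beta$ are additive over the even and odd parts of $\phi$, so we may assume that $\phi$ has definite parity in $x$. In the foot,
$$\phi=\sum_lb_l\sin(\xi_l(r-x))\,\frac{\sinh(\kappa_l(y+a))}{\kappa_l},\qquad\xi_l=\frac{\pi l}{2r},\quad\kappa_l=\sqrt{\xi_l^2-k^2},\tag{12}$$
where $l$ runs over the positive integers of one parity, and $r\sum b_l^2=k^2\beta$. For $\xi_l>k$ write $\xi_l=k\cosh\alpha_l$ and $\kappa_l=k\sinh\alpha_l$.

Let $\Sigma$ be the segment from $(r,0)$ to $(0,r)$, with normal pointing away from the origin. Define
$$W_\alpha=\sin\big(k(r-x)\cosh\alpha\big)\,e^{-ky\sinh\alpha},\qquad G(\alpha)=2e^{-\alpha}\int_\Sigma(W_\alpha\partial_n\phi-\phi\,\partial_nW_\alpha)\,ds .$$
The function $W_{\alpha_l}$ solves the Helmholtz equation, vanishes on the side walls of the foot, and has the parity of $\phi$. Apply Green's identity on the union of the foot and the triangle with vertices $(\pm r,0)$, $(0,r)$. This is legitimate because $\nabla\phi=O(\rho'^{-1/3})$ at the corners, and it gives
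$$G(\alpha_l)=r\,e^{-\alpha_l}\,b_l\,e^{\kappa_la}.\tag{13}$$

In the half-strip $\operatorname{Re}\alpha>0$, $|\operatorname{Im}\alpha|<\pi/4$, we have $|\operatorname{Im}\cosh\alpha|\le\operatorname{Re}\sinh\alpha$. On $\Sigma$, where $r-x=y$, it follows that
$$|W_\alpha|\le k|e^\alpha|\,y,\qquad|\nabla W_\alpha|\le2k|e^\alpha| .$$
Interior estimates give $|\nabla\phi|\le C(k+1/y)M$ on $\Sigma$. Thus $|G|\le Ck^2M$ in the half-strip. The map $z=\sinh2\alpha$ takes the half-strip onto the right half-plane and $\alpha_l$ to $z_l=2\xi_l\kappa_l/k^2$. From now on we regard $G$ as a function of $z$.

Let $A$ be a large constant, put $T=A^2K$, and let $\mathcal Z=\{l:T\le\kappa_l\le2T\}$. This set has $\asymp T^2/k$ elements. The corresponding points $z_l$ are $\asymp T/k$ and are at least $c/k$ apart. By (13), $|G(z_l)|\le e^{CT}\sqrt\beta$ at each of them.

Form the Blaschke product
$$\mathcal B(z)=\prod_{l\in\mathcal Z}\frac{z-z_l}{z+z_l},$$
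and let $\mathcal B_l$ be the same product without its $l$th factor. Then $|\mathcal B_l(z_l)|\ge(c/k)^{|\mathcal Z|}=e^{-o(T)}$. So the interpolant $P=\sum_{l\in\mathcal Z} G(z_l)\mathcal B_l/\mathcal B_l(z_l)$ is bounded by $e^{CT}\sqrt\beta$. Dividing $G-P$ by $\mathcal B$ preserves its supremum, whence
$$|G|\le Ck^2M|\mathcal B|+e^{CT}\sqrt\beta .$$
If $\kappa_l>2T$ and $\xi_l\le Ak$, then $z_l$ exceeds all the zeros of $\mathcal B$, and $z_l\le2A^2$. Since $K^3=k^2\Lambda$, for $A$ large we have
$$|\mathcal B(z_l)|\le\exp\Big(-\sum_{l'\in\mathcal Z}\frac{z_{l'}}{z_l}\Big)\le\exp\Big(-\frac{cT^3}{A^2k^2}\Big)\le e^{-A\Lambda}.$$

We now sum (12) on $y\le-\ell$. The $O(k)$ terms with $\kappa_l$ imaginary or at most $2T$ contribute at most $e^{CT}\sqrt\beta$. By (13), every other term is at most $C|G(z_l)|e^{-\kappa_l\ell}$. For $\xi_l\le Ak$ we use the last two displays. For $\xi_l>Ak$ we use $|G|\le Ck^2M$ and $\kappa_l\ge\xi_l/2$. Altogether,
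$$M_0\le CAk^3e^{-A\Lambda/2}M+e^{CT}\sqrt\beta .$$
Take $A>2C_0+2$. Then (11) lets us absorb the first term, and $M\le e^{CK}\sqrt\beta$. This proves (6). ∎

The matrix element $f$ measured in [1] is a positively weighted integral of $E^{-1}|\partial_n\phi|^2$ over the base and the symmetry axis of the foot, for odd modes. It satisfies $c\beta\le f\le CM^2$. So $\log f$, $\log\beta$ and $\log w$ agree up to $O(K)$, and each may serve as the measure of leakage.

## IV. Variation of the foot depth

A regular level can hybridize with a chaotic one at an avoided crossing [7]. We show that, for most depths, this does not happen on an exponential scale at high energy. The argument combines Hassell's method [6] with a level-counting estimate of Wegner type [15]. Theorem 1 allows it to be applied to all modes.

**Proposition 1.** *There is a set $\mathcal E\subset(0,\infty)$ of Hausdorff dimension zero with the following property. If $a\notin\mathcal E$, then for all but finitely many labels $\sigma$, every mode of $\Omega_a$ satisfies*
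$$|E-\lambda_\sigma|>e^{-\Xi(k_\sigma)/4}\,w.\tag{14}$$

*Proof.* Work in a compact interval of depths, enlarged slightly when needed. Fix $\sigma$ and write $\lambda=\lambda_\sigma$, $k=k_\sigma$. For $e^{-k}\le\delta\le1$, let $X(\delta)$ be the set of depths at which some mode has $|E-\lambda|\le\delta w$.

*The set $X(\delta)$ has small measure.* By analytic perturbation theory [16], an orthonormal eigenbasis can be arranged in branches analytic in $a$. Hadamard's formula gives $E_j'(a)=-E_j\beta_j$, as in [5,6]. The branches decrease, so by Weyl's bound at the largest depth only $O(k^2)$ of them come within 1 of $\lambda$.

Let $a\in X(\delta)$. The base weight of a mode is at most the sum of the base weights over an orthonormal basis of its eigenspace. So (6) gives a branch with
$$|E_j-\lambda|\le\min(1,\delta_1|E_j'|),\qquad\delta_1=e^{CK}\delta .$$
By (6) and (7), $|E_j'|\ge e^{-Ck}$ there. With $\eta=\delta_1e^{-Ck}$ we have $|E_j-\lambda|+\eta\le2\delta_1|E_j'|$. The depths at which this occurs for a given branch have measure at most
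$$2\delta_1\int_{|E_j-\lambda|\le1}\frac{|E_j'|\,da}{|E_j-\lambda|+\eta}\le4\delta_1\log(1+1/\eta)\le Ck\delta_1 .$$
Summing over branches gives $|X(\delta)|\le e^{CK}\delta$.

*Resonances persist over short intervals.* Now take $\delta=e^{-\Xi/4}$ and $\delta'=k^{C_1}\delta$, with $C_1$ large. We claim that $a\in X(\delta)$ implies $[a-\delta,a]\subset X(\delta')$.

Let $\phi$ be the resonant mode of $\Omega_a$, and let $a'\in[a-\delta,a]$. Put $\zeta=\chi(y)\phi(x,-a')$, where $\chi$ is a fixed smooth cutoff equal to 1 near the base and vanishing near the opening. Near the base, the derivatives of $\phi$ up to order three are at most $k^C\sqrt w$. Since $\phi(x,-a)=0$, we get $\|\zeta\|_{H^2}\le k^C\delta\sqrt w$.

The function $\tilde\phi=\phi-\zeta$ satisfies the Dirichlet condition on $\Omega_{a'}$. Its norm in the foot of $\Omega_{a'}$ is at least $\sqrt w/2$. The residual $\mathcal F=(-\Delta-E)\tilde\phi$ is supported in that foot, and $\|\mathcal F\|\le k^C\delta\sqrt w$.

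Expand $\tilde\phi=\sum c_i\tilde\phi_i$ in modes of $\Omega_{a'}$, with eigenvalues $\tilde E_i$ and foot weights $\tilde w_i$. Then $(\tilde E_i-E)c_i=\langle\mathcal F,\tilde\phi_i\rangle$. Suppose $a'\notin X(\delta')$, so that $|\tilde E_i-\lambda|>\delta'\tilde w_i$ for all $i$. We estimate the expansion in the foot, in three parts.

- The terms with $|\tilde E_i-\lambda|>1$ have total norm at most $2\|\mathcal F\|$.
- If $2|E-\lambda|<|\tilde E_i-\lambda|\le1$, then $|c_i|\sqrt{\tilde w_i}\le\|\mathcal F\|\tilde w_i/|\tilde E_i-E|\le2\|\mathcal F\|/\delta'$.
- If $|\tilde E_i-\lambda|\le2|E-\lambda|$, then $\tilde w_i\le2\delta w/\delta'$ and $|c_i|\le2$.

The last two classes contain $O(k^2)$ terms. Hence
$$\tfrac12\sqrt w\le k^C\big(\delta/\delta'+\sqrt{\delta/\delta'}\big)\sqrt w,$$
which is false for $C_1$ large. The claim follows.

*Covering.* By the claim and the bound on $|X(\delta')|$, a $\delta$-separated subset of $X(\delta)$ has at most $e^{CK}$ points. Thus $X(\delta)$ is covered by $e^{CK}$ intervals of length $2\delta$. For every $s>0$,
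$$\sum_\sigma e^{CK(k_\sigma)}e^{-s\Xi(k_\sigma)/4}<\infty .$$
So the depths that lie in infinitely many of these sets have zero $s$-dimensional measure, for every $s>0$. Take the union over countably many compact intervals. ∎

## V. Percival's conjecture and dynamical tunneling

**Theorem 2.** *Let $a\notin\mathcal E$.*

*(i) For every mode with $k$ large, and every label with $k/2\le k_\sigma\le2k$,*
$$\langle\phi,\psi_\sigma\rangle^2\le e^{\Xi}\min\Big(\frac w{\gamma_\sigma},\frac{\gamma_\sigma}w\Big).$$

*(ii) Let $(\phi_j)$ be any orthonormal basis of modes. There is a one-to-one pairing between a set of modes and a set of labels, which includes all but finitely many modes with $w_j\le e^{-\Xi(k_j)}$ and all but finitely many labels with $\gamma_\sigma\le e^{-\Xi(k_\sigma)}$. Each pair satisfies $|k_j-k_\sigma|\le1$ and*
$$\big|\log w_j-\log\gamma_\sigma\big|\le2\Xi(k_j),\qquad\big|\log|E_j-\lambda_\sigma|-\log\gamma_\sigma\big|\le3\Xi(k_j).\tag{15}$$

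*(iii) Every mode with $k$ large and $w\le e^{-\Xi}$ lies within $e^{-\Xi/3}$, in $L^2$, of the span of the $\psi_\sigma$ with $\sigma\in\mathcal M$ and $|\log\gamma_\sigma-\log w|\le2\Xi$.*

No separation of the Bessel zeros is assumed. The theorem holds even if some half-disc levels are exponentially close to each other.

### A. Proof of the tunneling law

Green's identity on $D$ gives
$$(\lambda_\sigma-E)\langle\phi,\psi_\sigma\rangle=\int_I\phi\,\partial_y\psi_\sigma\,dx.\tag{16}$$
The right side is the coupling element used in [7]. By (5) and Lemma 1(b),
$$(\lambda_\sigma-E)^2\langle\phi,\psi_\sigma\rangle^2\le e^{C\Lambda}w\gamma_\sigma.\tag{17}$$
Proposition 1 gives $|E-\lambda_\sigma|\ge e^{-\Xi/3}w$; this is trivial when $|E-\lambda_\sigma|>1$. Inserting it in (17) gives the bound $e^\Xi\gamma_\sigma/w$ in (i). The other bound is contained in (5).

For (iii), the foot and the labels outside $\mathcal M$ carry squared norm at most $e^{C\Lambda}w$, by (5). Each excluded label in $\mathcal M$ carries at most $e^{-\Xi}$, by (i). The total is less than $e^{-2\Xi/3}$.

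For (ii), form a bipartite graph by joining $j$ to $\sigma$ when
$$|k_j-k_\sigma|\le1\quad\text{and}\quad\langle\phi_j,\psi_\sigma\rangle^2\ge k_j^{-5}.$$
At high energy every edge satisfies (15). The first inequality follows from (i), and the second from the first together with (14) and (17). It remains to find a matching.

If $w_j\le e^{-\Xi(k_j)}$, then (5) and Weyl's bound give
$$\sum_{\sigma\sim j}\langle\phi_j,\psi_\sigma\rangle^2\ge1-Ck_j^{-3}.\tag{18}$$
In the other direction, the functions $\phi_j/k_j$ are orthonormal for the Dirichlet form. So (16), the trace theorem and Lemma 1(b) give
$$\sum_j\frac{(\lambda_\sigma-E_j)^2}{E_j}\langle\phi_j,\psi_\sigma\rangle^2\le k_\sigma^C\gamma_\sigma .$$
The factor $(\lambda_\sigma-E_j)^2/E_j$ is at least 1 when $|k_j-k_\sigma|>1$. Hence, if $\gamma_\sigma\le e^{-\Xi(k_\sigma)}$,
$$\sum_{j\sim\sigma}\langle\phi_j,\psi_\sigma\rangle^2\ge1-Ck_\sigma^{-3}.\tag{19}$$

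The errors in (18) and (19) are summable. Remove finitely many modes and labels from the two sets to be covered, so that each error sum is less than 1. Take a finite set of $N$ remaining modes and sum (18) over it. By Bessel's inequality each neighboring label contributes at most 1. So there are more than $N-1$ neighbors, hence at least $N$. The same holds for labels, by (19).

The graph is locally finite, so Hall's theorem gives a matching covering the remaining modes and another covering the remaining labels. By the Mendelsohn–Dulmage, or Schröder–Bernstein, argument [17], their union contains one matching that covers both. ∎

### B. No exceptional sequences

We define semiclassical measures using symbols compactly supported over the open set $\Omega$.

**Corollary 1.** *Let $a\notin\mathcal E$, and let $\omega$ be the semiclassical measure of any sequence of modes with $k\to\infty$. Pass to a subsequence along which $(2k)^{-1}\log(1/w)\to s$. Then $0\le s\le S(R)$.*

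- *If $s>0$, then $\omega$ is supported on the single torus $|L|=\tau$ with $S(\tau)=s$.*
- *If $s=0$, then $\omega$ gives no mass to the regular region.*

*Every value $s\in(0,S(R)]$ occurs.*

At $s=S(R)$ the torus collapses onto the arc, and the interior measure is zero.

*Proof.* The range of $s$ follows from (7). Let $s>0$. By Theorem 2(iii) and Lemma 1(a), $\phi=u+o(1)$, where $u$ is a combination of half-disc modes with $m/k\to\tau$ uniformly. Then $(k^{-2}\partial_\theta^2+\tau^2)u\to0$ in $L^2(D)$, which forces $|L|=\tau$ on the support of $\omega$. There are labels with $\tau_\sigma$ tending to any given $\tau\in(r,R]$ (see App. B), and their partners in Theorem 2(ii) realize $s=S(\tau)$.

Let $s=0$, and fix a small $\eta>0$. Choose $\chi(\rho)$ vanishing for $\rho\le r+\eta/2$ and equal to 1 for $\rho\ge r+\eta$. Then $\chi\phi\in H_0^1(D)$ and $\|(\Delta+k^2)\chi\phi\|=O(k)$. So the labels with $|k_\sigma-k|>\sqrt k$ contribute $O(k^{-1/2})$ to $\chi\phi$.

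Among the other labels, consider those with $m\ge(r+3\eta)k$. They have $\tau_\sigma\ge r+2\eta$. Since $w\ge e^{-o(k)}$, Theorem 2(i) makes $\langle\phi,\psi_\sigma\rangle$ exponentially small. So is $\|(1-\chi)\psi_\sigma\|$, by Lemma 1(a) with $r+\eta$ in place of $r$. Thus, up to $o(1)$, $\chi\phi$ contains only angular orders $m<(r+3\eta)k$. It follows that $\omega$ vanishes on the part of the hat's phase space where $|L|>r+3\eta$, since $\chi=1$ there. Let $\eta\to0$. ∎

## VI. Density of tunneling modes

Let $\mathcal N(E,g)$ count the modes of the basis with $E_j\le E$ and $w_j\le e^{-g}$. Put $k=\sqrt E$, $p_0=\sqrt{1-r^2/R^2}$, and, for $g>0$,
$$V(k,g)=\frac1\pi\iint_{\substack{0<\kappa\le k,\ r<\tau<R\\2\kappa S(\tau)\ge g}}\kappa\sqrt{R^2-\tau^2}\,d\tau\,d\kappa .$$
The regular fraction of phase space is [1]
$$\mu_{\rm reg}=\frac{R^2}{|\Omega|}\Big(\arccos\frac rR-\frac{p_0r}R\Big).$$

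**Corollary 2.** *Let $a\notin\mathcal E$. For $g\ge4\Xi$,*
$$V(k,g+3\Xi)-Ck\le\mathcal N(E,g)\le V(k,g-3\Xi)+Ck.\tag{20}$$
*In particular, if $g/\Xi\to\infty$ and $g/k\to0$, then*
$$\mathcal N(E,g)=\mu_{\rm reg}\frac{|\Omega|}{4\pi}E-(1+o(1))\,\frac{9p_0R}{16\pi}\Big(\frac{2r}3\Big)^{1/3}(gE)^{2/3}.\tag{21}$$

*Proof.* By App. B, the number of labels with $k_\sigma\le k$ and $2k_\sigma S(\tau_\sigma)\ge g$ is $V(k,g)+O(k)$. Changing $k$ by 1 changes $V$ by $O(k)$. So Theorem 2(ii) and Lemma 1(a) give (20).

Direct integration shows that $V(k,0^+)$ is the first term of (21). As $\tau\downarrow r$ we have $S(\tau)\sim\frac{2\sqrt2}3r^{-1/2}(\tau-r)^{3/2}$. For $\kappa\gg g$, the curve $2\kappa S(\tau)=g$ is therefore $\tau-r\sim(9rg^2/32\kappa^2)^{1/3}$. The range $\kappa\le\sqrt{gk}$ contributes only $O(gk)=o((gE)^{2/3})$. Hence
$$V(k,0^+)-V(k,g)\sim\frac{p_0R}\pi\Big(\frac{9rg^2}{32}\Big)^{1/3}\int_0^k\kappa^{1/3}\,d\kappa .$$
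This equals the magnitude of the second term of (21). Shifting $g$ by $3\Xi$ changes it by a factor $1+o(1)$. ∎

That second term is the integral over $[0,E]\times[0,g]$ of the density
$$\frac{p_0R}{4\pi}\Big(\frac{2r}{3gE}\Big)^{1/3}.$$
We count both parities. For the foot width $2r=1$ used in [1], this is twice the density derived there heuristically for odd modes. Thus (21) confirms both the exponent $-1/3$ and the constant, in integrated form and in the stated range of $g$.

These results also contain Percival's conjecture in the form proved by Gomes. Call $\phi_j$ regular if $w_j\le\exp(-k_j^{0.95})$. By (21) such modes have density $\mu_{\rm reg}$. By Theorem 2(iii) their measures vanish on the open chaotic region. The local Weyl law then forces a density-one subset of the other modes to have full mass there, and Galkowski's theorem [4] makes a density-one subset of these equidistribute.

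## VII. Conclusion

In every mushroom, including the one computed in [1], the Barnett–Betcke rate bounds the leakage of each mode from below, up to a subexponential factor. Outside a set of depths of dimension zero, it gives the exact exponential order of both the leakage and the level shift. For those depths no semiclassical measure mixes the regular and chaotic regions, or two different tori.

Three limitations remain. We do not know whether a prescribed depth, such as $a=1$, lies outside $\mathcal E$. Our error factor is too large to distinguish the algebraic prefactors proposed in [1] and [7]. Finally, (21) requires $g\gg E^{4/9}\log E$, so it does not cover the fixed window of weights sampled in [1]. Can the loss in Theorem 1 be reduced to a power of $k$? That would be a natural first step toward the last two problems.

## Appendix A: Bessel estimates

We prove Lemma 1. The function $J_m$ increases on $[0,m]$, and $|J_m|,|J_m'|\le1$ on the real line. Olver's uniform asymptotics [10, §10.20] give
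$$J_m(m\operatorname{sech}\alpha)=\exp\big(-m(\alpha-\tanh\alpha)+O(\log(m+1))\big)$$
for $\alpha\ge0$ in a bounded range. In particular $J_m\ge(m+1)^{-C}$ on $[m-\frac12,m]$. Since $m<k_\sigma R$, this gives $c\le N_\sigma\le k_\sigma^C$. It also gives $k_\sigma^{-C}\le\gamma_\sigma\le1$ when $\tau_\sigma\le r$.

When $\tau_\sigma>r$, monotonicity places $\gamma_\sigma$ between $k_\sigma^{-C}J_m(k_\sigma r-1)^2$ and $k_\sigma^CJ_m(k_\sigma r)^2$. With $\cosh\alpha=\tau_\sigma/r$ we have $m(\alpha-\tanh\alpha)=k_\sigma S(\tau_\sigma)$. Shifting the argument by 1 changes this exponent by $O(1)$. This proves (a).

On $I$ we have $|\partial_y\psi_\sigma|=N_\sigma m|J_m(k_\sigma|x|)|/|x|$. On $|x|\ge1/k_\sigma$, the integral of its square is at most $Cm^2k_\sigma^3\gamma_\sigma$. On $|x|<1/k_\sigma$, apply the interior gradient estimate to the odd extension of $\psi_\sigma$. This proves (b).

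The number of Dirichlet eigenvalues below $k^2$ for the disc of radius $R$ is $R^2k^2/4-Rk/2+O(k^{2/3})$ [18]. This bounds $|\mathcal M|$. Consecutive zeros of $J_m$, $m\ge1$, are more than $\pi$ apart, which completes (c).

## Appendix B: Counting half-disc modes

By the uniform asymptotics of Bessel zeros [10, §10.21], the number of $n$ with $k_{(m,n)}\le\kappa$ is $\nu(m,\kappa)+O(1)$, uniformly in $m$. Here
$$\nu(m,\kappa)=\frac1\pi\int_{m/R}^{\kappa}\sqrt{R^2-m^2/t^2}\,dt$$
for $\kappa\ge m/R$, and $\nu=0$ otherwise.

Where $\tau=m/\kappa>r$, the function $\kappa S(m/\kappa)$ has $\kappa$-derivative $-\sqrt{\tau^2-r^2}$ and $m$-derivative $\operatorname{arccosh}(\tau/r)$. So the condition $2\kappa S(m/\kappa)\ge g$ reads $\kappa\le\kappa_*(m)$, where $0\le\kappa_*'\le1/r$.

The required number of labels is therefore
$$\sum_{m\le kR}\nu\big(m,\min(k,\kappa_*(m))\big)+O(k).$$
The summand is uniformly Lipschitz in $m$, so replacing the sum by an integral costs $O(k)$. The substitution $m=t\tau$ turns that integral into $V(k,g)$.
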